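\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcI}{\mathcal{I}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}}
\renewcommand{\Re}{{\rm Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}{\bf Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Random flux and singular hopping]{On localization for the random flux model and for singular off-diagonal disorder on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

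\begin{abstract}
We prove Anderson localization and strong dynamical localization near both spectral edges for the nearest-neighbor operator on $\Z^d$, $d\geq 2$, with i.i.d.\ hopping amplitudes and no potential. The law of the amplitudes may be any compactly supported probability measure on $\C\setminus\{0\}$ other than a point mass. This covers random signs and the random flux model with uniform phases. As in the work of Bourgain and of Liu--Shi--Zhang on alloy-type Bernoulli potentials, the Wegner estimate is produced inside a multi-scale analysis, from free variables whose influences lie on separated exponential scales. Here these influences have no sign. We recover a sign from a determinant identity, by which varying the four amplitudes of a plaquette imitates the deletion of that plaquette.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The classical proofs of localization in dimension $d\geq2$, by multi-scale analysis (MSA) \cite{FS83,DK89} or by fractional moments \cite{AM93}, use two features of a random potential. Its law is regular, and the eigenvalues depend monotonically on each variable. Together these give the Wegner estimate. Much work has gone into removing one feature while keeping the other.

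Regularity was first removed by Bourgain \cite{Bou04}, for an alloy-type Bernoulli potential with exponential tails. He proved the Wegner estimate one scale at a time. The variables at certain {\it free sites} move a resonant eigenvalue by positive amounts of very different sizes, and a Sperner-type inequality then shows that the eigenvalue is not concentrated. Liu, Shi and Zhang \cite{LSZ25} streamlined this scheme and extended it to long-range hopping. For the standard Anderson--Bernoulli model, localization near the edge was proved on $\R^d$ by Bourgain--Kenig \cite{BK05}, on $\Z^2$ by Ding--Smart \cite{DS20}, on $\Z^3$ by Li--Zhang \cite{LZ22}, and recently on $\Z^d$ for all $d\geq2$ by Li--Liu--Zhang \cite{LLZ26}. See also \cite{Imb21} for potentials with many values and \cite{LSZ26} for a hierarchical model. In all these models each variable multiplies a nonnegative operator.

Monotonicity fails when the disorder is in the hopping. The basic example is the {\it random flux model} \cite{LF81}, in which every edge carries an independent random phase. Its real version, with random signs, is the coupling matrix of the $\pm J$ spin glass. The known results require a density. Klopp--Nakamura \cite{KN03} proved edge localization when the moduli of the amplitudes have one. For purely magnetic disorder on $\Z^2$, Nakamura \cite{Nak00} proved Lifshitz tails, and Klopp--Nakamura--Nakano--Nomura \cite{KNNN03} proved localization for fluxes that are correlated so as to cancel in pairs. Erd\H{o}s--Hasler \cite{EH12} treated independent fluxes on $\Z^2$ with a smooth density that vanishes near $0$ and $\pi$. These results cover neither uniform phases nor random signs, and to our knowledge localization was open for both models in every dimension $d\geq2$.

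In this paper we remove regularity and monotonicity together, and settle both cases.

\subsection{Main results}
Let $d\geq2$, let $e_1,\dots,e_d$ be the standard basis, and write $|x|=\max_i|x_i|$. We study
\[
(H\psi)(x)=\sum_{i=1}^d\Big(t_{x,i}\,\psi(x+e_i)+\overline{t_{x-e_i,i}}\,\psi(x-e_i)\Big),\qquad \psi\in\ell^2(\Z^d),
\]
where the amplitudes $t_{x,i}$ are i.i.d.\ with law $\mu$. We assume:
\begin{itemize}
\item[\textbf{(A1)}] $\supp\,\mu$ is a compact subset of $\C\setminus\{0\}$;
\item[\textbf{(A2)}] $\supp\,\mu$ contains two distinct points $a,a'$.
\end{itemize}
After rescaling, $0<t_*\leq|t|\leq1$ on $\supp\,\mu$ and the value $1$ is attained. Then $\sigma(H)=[-2d,2d]$ almost surely. Indeed, $\|H\|\leq 2d$, and there are arbitrarily large cubes on which all amplitudes are close to one unimodular constant, which can be gauged away. Let $P_E$ denote the projection onto $\ker(H-E)$.

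\begin{thm}\label{Main}
Assume \textbf{(A1)} and \textbf{(A2)}. There are $\delta,C>0$ depending on $d,\mu$, and $\zeta>0$ depending on $d$, such that the following holds. Almost surely, the spectrum of $H$ in $\{|E|\geq 2d-\delta\}$ is pure point, and the corresponding eigenfunctions decay exponentially. Moreover,
\begin{equation}\label{SDL}
\E\sum_{|E|\geq 2d-\delta}|P_E(x,y)|\leq Ce^{-|x-y|^{\zeta}}\qquad\text{for all }x,y\in\Z^d .
\end{equation}
\end{thm}

\begin{rmk}
The theorem applies to $\mu=\rho\delta_1+(1-\rho)\delta_{-1}$ for every $0<\rho<1$, to the uniform law on the unit circle or on the $n$-th roots of unity ($n\geq2$), and to two-valued positive hopping. For these uniform laws and $d=2$, the plaquette fluxes are independent and uniform. The bound \eqref{SDL} gives strong dynamical localization, because the sum dominates $|\langle\delta_x,e^{-isH}\one_{\{|H|\geq 2d-\delta\}}\delta_y\rangle|$ for all times $s$. For $d=1$ all phases can be gauged away, so the condition $d\geq 2$ is needed.
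\end{rmk}

Conjugation by $(-1)^{x_1+\dots+x_d}$ sends $H$ to $-H$, so it suffices to treat $\mcI=[2d-\delta,2d]$. For a finite set $\Lambda$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, and put
\[
K_\Lambda=E-H_\Lambda,\qquad G_\Lambda=K_\Lambda^{-1}.
\]
We extend $G_\Lambda$ by zero outside $\Lambda$. Theorem \ref{Main} is deduced from estimates on $G_\Lambda$, which we state next.

For an even integer $\ell$, an {\it $\ell$-block} is a set $\ell n+\{0,\dots,\ell-1\}^d$ with $n\in\Z^d$. An {\it $\ell$-domain} is a finite union of $\ell$-blocks. For an $\ell$-block $B$, let $B^*$ be the cube of side $3\ell$ with the same center. An {\it $\ell$-cell} is an $\ell$-domain contained in some $B^*$. We tile $\Z^d$ by the {\it plaquettes}
\[
\{x,\ x+e_1,\ x+e_1+e_2,\ x+e_2\},\qquad x_1,x_2\text{ even},
\]
and write $p(y)$ for the plaquette containing $y$. It lies in the same $\ell$-block as $y$. A {\it chain} is a finite sequence of sites in which consecutive sites are at distance at most $2$.

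Fix a large even integer $\ell_0$, and set
\begin{equation}\label{param}
\begin{gathered}
\kappa=\frac1{10d+50},\qquad \ell_{k+1}=\ell_k^{1/\kappa},\qquad \delta=\ell_0^{-1/5},\\
\gamma_0=\frac{\delta}{2d},\quad \gamma_{k+1}=\gamma_k-2\ell_k^{-1/2},\qquad
\alpha_0=\frac1{4d},\quad \alpha_{k+1}=\alpha_k-2e^{-\sqrt{\ell_k}}.
\end{gathered}
\end{equation}
For $\ell_0$ large we have $1\geq\gamma_k\geq\gamma_0/2\geq\ell_0^{-1/4}$ and $\alpha_k\geq 1/(8d)$ for all $k$. An $\ell_k$-cell $\Lambda$ is {\it good} at energy $E$ if $K_\Lambda$ is invertible and
\begin{itemize}
\item[\textbf{(G1)}] $|G_\Lambda(x,y)|\leq e^{\sqrt{\ell_k}}e^{-\gamma_k|x-y|}$ for all $x,y\in\Lambda$;
\item[\textbf{(G2)}] every chain in $\Lambda$ of diameter at least $\ell_k/10$ contains a site $y$ with $G_\Lambda|_{p(y)}\geq\alpha_k$.
\end{itemize}
Here $G_\Lambda|_p$ is the $4\times4$ submatrix indexed by $p$, and the inequality is one of Hermitian matrices. An $\ell_k$-block $B$ is {\it good} if all $\ell_k$-cells contained in $B^*$ are good, and {\it bad} otherwise.

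\begin{thm}\label{Green}
Assume \textbf{(A1)} and \textbf{(A2)}, and let $\ell_0\geq C(d,\mu)$. For every $E\in\mcI$, every $k\geq0$ and every $\ell_k$-block $B$,
\begin{equation}\label{badprob}
\P(B\text{ is bad at energy }E)\leq e^{-\ell_k^{\kappa}}.
\end{equation}
\end{thm}

\begin{rmk}
Only \textbf{(G1)} is needed to deduce Theorem \ref{Main}. Property \textbf{(G2)} is carried through the induction in order to supply free plaquettes.
\end{rmk}

\subsection{New ingredients of the proof}
We take the overall plan from \cite{Bou04,LSZ25}. A Wegner estimate at the next scale is extracted from variables that are still free, at increasing distances from the bad blocks. The influence of each group of variables dominates that of all later groups. In \cite{Bou04,LSZ25} the positive tail of the single-site potential gives every influence a sign and a lower bound. Changing a hopping amplitude is instead an indefinite perturbation of rank two, so neither this lower bound nor Sperner's lemma is available. We replace them as follows.
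\begin{itemize}
\item {\it Free plaquettes.} The mixed difference of a determinant in the four amplitudes of a plaquette $p$ is a nonzero multiple of the determinant with $p$ deleted (Lemma \ref{plaq}). So a resonance that survives all changes of these amplitudes must also survive the deletion of $p$.
\item {\it Propagation of positivity.} Deleting $p$ has an influence of definite sign wherever $G|_p>0$. At large scales $G$ is not a positive operator. However, \textbf{(G2)} shows that it is positive on some plaquette along every long chain.
\item {\it A monotone count without monotone disorder.} We reveal the amplitudes slab by slab and count the large singular values of a boundary self-energy. This count cannot increase across a regular slab. It stays constant only if an explicit scalar takes a prescribed value, up to a tiny error (Lemma \ref{count}).
\end{itemize}
Several auxiliary ideas come from earlier work. Removing resonances one at a time, with an influential site in each new layer, goes back to Imbrie \cite{Imb21}. The cone property (Lemma \ref{cone}) is used in \cite{Imb21,LZ22}, and it is combined with a martingale argument in \cite{LSZ26}. Steering a chain past defects of all smaller scales is in the spirit of \cite{LZ22}. Cells play the role of the elementary regions of \cite{BGS02}.

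\subsection{Organization and notation}
The initial scale is treated in \S\ref{sec2} and the induction in \S\ref{sec3}. In \S\ref{sec4} we eliminate the energy and prove Theorem \ref{Main}. Appendix \ref{app} lists the matrix identities that we use.
\begin{itemize}
\item Constants $c,C,c_0,C_1,\dots$ are positive and depend only on $d$ and $\mu$. We always take $\ell_0$ large in terms of them.
\item $\one_\Lambda$ is the projection onto $\ell^2(\Lambda)$, and $|\Lambda|$ is the cardinality of $\Lambda$.
\item $\|\cdot\|$ is the $\ell^2$ norm or the operator norm, and $s_1(X)\geq s_2(X)\geq\cdots$ are the singular values of $X$.
\end{itemize}

\section{Green's function estimates at the initial scale}\label{sec2}

\begin{thm}\label{initial}
The bound \eqref{badprob} holds for $k=0$ and all $E\in\mcI$.
\end{thm}

\begin{proof}
For an edge $e=\{x,y\}$ put
\[
q_e(\psi)=|\psi(x)|^2+|\psi(y)|^2-2\Re\big(\overline{\psi(x)}H(x,y)\psi(y)\big)\geq\big(|\psi(x)|-|\psi(y)|\big)^2.
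\]
Then $\langle\psi,(2d-H)\psi\rangle=\sum_eq_e(\psi)$.

Suppose that three amplitudes of a plaquette $p$ equal $a$ and the fourth equals $a'$. We claim that $\sum_{e\subset p}q_e$ is positive definite on $\C^p$. If it vanished at some $\psi\neq0$, then $|\psi|$ would be constant on $p$. This forces $|a|=|a'|=1$ and $\psi(x)=H(x,y)\psi(y)$ on every edge of $p$. Going around $p$ gives $a\overline{a'}=1$, which contradicts $a\neq a'$. By continuity there is $c>0$ such that, with probability at least $c$,
\begin{equation}\label{frus}
\sum_{e\subset p}q_e(\psi)\geq c\sum_{x\in p}|\psi(x)|^2\qquad\text{for all }\psi .
\end{equation}
These events are independent for distinct plaquettes.

Let $R=2\lfloor\ell_0^{1/(10d)}\rfloor$. Outside an event of probability at most
\[
C\ell_0^d(1-c)^{R^d/4}\leq e^{-\ell_0^\kappa},
\]
every $R$-block $Q$ meeting $B^*$ contains a plaquette satisfying \eqref{frus}. Join $x\in Q$ to this plaquette by a path in $Q$ of length at most $dR$. The Cauchy--Schwarz inequality gives $|\psi(x)|^2\leq CR\sum_{e\subset Q}q_e(\psi)$. Summing over $x$ and $Q$, we obtain for every $\Lambda\subset B^*$
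\[
2d-H_\Lambda\geq cR^{-d-1}\geq2\delta ,
\]
because $(d+1)/(10d)<1/5$. The spectrum of $H_\Lambda$ is symmetric, so $\|H_\Lambda\|\leq2d-2\delta$. For $E\in\mcI$ the Neumann series gives
\[
|G_\Lambda(x,y)|\leq\sum_{n\geq|x-y|}\frac{\|H_\Lambda\|^n}{E^{n+1}}\leq\delta^{-1}e^{-\gamma_0|x-y|},
\]
which implies \textbf{(G1)}. Finally, $0<K_\Lambda\leq4d$ gives $G_\Lambda\geq\alpha_0$ on $\ell^2(\Lambda)$, and hence \textbf{(G2)}.
\end{proof}

\section{Green's function estimates at large scales}\label{sec3}

We begin with a reduction. For each finite $\Lambda$, only countably many $E$ satisfy $\P(E\in\sigma(H_\Lambda))>0$. Also, a cell that is good at energies $E_n\to E$ is good at $E$. By Fatou's lemma, it is therefore enough to prove \eqref{badprob} for those $E\in\mcI$ at which {\it almost surely every $K_\Lambda$ is invertible}. We fix such an $E$ throughout this section.

Fix $k\geq0$ and write
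\begin{gather*}
\ell=\ell_k,\qquad L=\ell_{k+1}=\ell^{10d+50},\qquad \gamma'=\gamma_{k+1}\geq\ell^{-1/4},\\
w=\ell^2,\qquad J=\ell^{2d+5},\qquad S=\ell^{2d+10},\qquad \beta=e^{2\sqrt\ell},\qquad \varepsilon=e^{-\ell^{3/2}}.
\end{gather*}
All domains below lie in a cube of side $3L$.

\subsection{A coupling lemma and the cone property}
Call an $\ell$-domain $D$ {\it regular} if $B^*\cap D$ is a good cell for every $\ell$-block $B\subset D$. This property depends only on the amplitudes inside $D$. Any union of good $\ell$-blocks is regular.

\begin{lem}\label{coupling}
Let $D$ be regular. Then:
\begin{enumerate}
\item $|G_D(x,y)|\leq2e^{\sqrt\ell}e^{-\gamma'|x-y|}$ for all $x,y\in D$;
\item $\|G_D\|\leq\beta$, and $\|\one_{A}G_D\one_{A'}\|\leq\varepsilon$ whenever $\dist(A,A')\geq w-1$;
\item every chain in $D$ of diameter at least $\ell/10$ contains a site $y$ with $G_D|_{p(y)}\geq\alpha_k-e^{-\sqrt\ell}$.
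\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $y$, and let $M=\max_xe^{\gamma'|x-y|}|G_D(x,y)|$. Let $x$ attain the maximum, let $B$ be its block, and put $\Lambda=B^*\cap D$. By \eqref{res},
\[
G_D(x,y)=G_\Lambda(x,y)+\sum_{u\in\Lambda,\ u'\in D\setminus\Lambda}G_\Lambda(x,u)H(u,u')G_D(u',y).
\]
The sum has at most $C\ell^d$ nonzero terms, and $|x-u'|>\ell$ in each of them. Hence \textbf{(G1)} gives
\[
M\leq e^{\sqrt\ell}+C\ell^de^{\sqrt\ell}e^{-(\gamma_k-\gamma')\ell}M\leq e^{\sqrt\ell}+M/2 .
\]

(2) The first bound follows from (1) and Schur's test. For the second, the Hilbert--Schmidt norm is at most $2(3L)^de^{\sqrt\ell}e^{-\gamma'(w-1)}$, and $\gamma'w\geq\ell^{7/4}$.

(3) Pass to a subchain with diameter between $\ell/10$ and $\ell/10+2$. Let $B$ be the block of its first site. The subchain lies in $\Lambda=B^*\cap D$, so \textbf{(G2)} gives a site $y$ on it with $G_\Lambda|_{p(y)}\geq\alpha_k$. The plaquette $p(y)$ is at distance more than $\ell/2$ from $D\setminus\Lambda$. By \eqref{res}, the matrices $G_D|_{p(y)}$ and $G_\Lambda|_{p(y)}$ differ in norm by at most $C\ell^de^{\sqrt\ell}e^{-\gamma_k\ell/2}\beta\leq e^{-\sqrt\ell}$.
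\end{proof}

\begin{lem}\label{cone}
Let $K_D\psi=f$, and extend $\psi$ by zero outside $D$. Let $e=\pm e_1$, and suppose that $x,x+e\in D$. Then
\[
|\psi(x)|\leq C_*\Big(\max_{x'}|\psi(x')|+|f(x+e)|\Big),\qquad C_*=4d/t_*,
\]
where $x'$ ranges over $x+e$, $x+2e$ and $x+e\pm e_i$ with $2\leq i\leq d$.
\end{lem}

\begin{proof}
Solve the equation at $x+e$ for $\psi(x)$, and use $|H(x+e,x)|\geq t_*$ and $|E|\leq 2d$.
\end{proof}

\subsection{Free plaquettes}
The next lemma is the only place in the induction step where \textbf{(A2)} is used.

\begin{lem}\label{plaq}
There is $c_0>0$ with the following property. Let $p$ be a plaquette. Fix a Hermitian matrix $\Sigma$ on $\C^p$ with $\|\Sigma\|\leq12d$, a vector $\varphi\in\C^p$, and $s\in\R$. With probability at least $c_0$ over the four amplitudes of $p$, either $K_p-\Sigma$ is singular or
\begin{equation}\label{anti}
\big|s-\langle\varphi,(K_p-\Sigma)^{-1}\varphi\rangle\big|\geq c_0|s| .
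\end{equation}
\end{lem}

\begin{proof}
List the sites of $p$ cyclically as $z_1,\dots,z_4$, starting in the direction $e_1$, and put $z_5=z_1$. Let $h_i=H(z_i,z_{i+1})$. Thus $h_1,h_2,\overline{h_3},\overline{h_4}$ are the four amplitudes of $p$. Consider the $5\times5$ determinant
\[
\Phi(h_1,\dots,h_4)=\det\begin{pmatrix}K_p-\Sigma&\varphi\\ \varphi^*&s\end{pmatrix}.
\]
Give each $h_i$ two values $h_i^0,h_i^1$. We claim that
\begin{equation}\label{mixed}
\sum_{\omega\in\{0,1\}^4}(-1)^{\omega_1+\dots+\omega_4}\,\Phi(h_1^{\omega_1},\dots,h_4^{\omega_4})=-2s\,\Re\prod_{i=1}^4(h_i^0-h_i^1).
\end{equation}
Expand $\Phi$ as a sum over permutations $\pi$. The left side annihilates every term that does not depend on all four variables. The term of $\pi$ depends on $h_i$ only if $\pi(z_i)=z_{i+1}$ or $\pi(z_{i+1})=z_i$. If this happens for all $i$, then the four sites of $p$ use the four edges exactly once each. So $\pi$ is one of the two rotations of $p$, and it fixes the fifth index. These two terms equal
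\[
-s\prod_{i=1}^4\big(h_i+\Sigma(z_i,z_{i+1})\big)
\]
and its complex conjugate. This proves \eqref{mixed}.

Let $O,O'$ be the discs of radius $|a-a'|/100$ around $a,a'$. Independently for each edge, draw the amplitude with superscript $0$ from $\mu$ conditioned on $O$, and the one with superscript $1$ from $\mu$ conditioned on $O'$. Two of the $h_i$ are amplitudes and two are conjugates of amplitudes. Hence
\[
\prod_{i=1}^4(h_i^0-h_i^1)=|a-a'|^4\prod_{i=1}^4(1+\theta_i),\qquad|\theta_i|\leq\tfrac1{50},
\]
and the real part is at least $|a-a'|^4/2$. By \eqref{mixed}, one of the sixteen values of $|\Phi|$ is always at least $|a-a'|^4|s|/16$. So some fixed $\omega$ has this property with probability at least $1/16$. Removing the conditioning, we get
\[
\P\big(|\Phi|\geq|a-a'|^4|s|/16\big)\geq\tfrac1{16}\min\{\mu(O),\mu(O')\}^4 .
\]
If $K_p-\Sigma$ is invertible, then
\[
\Phi=\det(K_p-\Sigma)\,\big(s-\langle\varphi,(K_p-\Sigma)^{-1}\varphi\rangle\big).
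\]
Since $|\det(K_p-\Sigma)|\leq(16d)^4$, the lemma follows.
\end{proof}

\subsection{Counting resonances slab by slab}\label{slabs}
Fix an $S$-domain $D$ and a {\it deterministic} family $\mcB$ of at most $\ell^2$ $\ell$-blocks contained in $D$. Let $Z_0\subset\Z$ be the projection of these blocks to the first coordinate. For $j\geq0$ put
\[
Z_j=\{s\in\Z:\dist(s,Z_0)\leq jw\},\qquad U_j=\{x\in D:x_1\in Z_j\},\qquad W_j=U_{j+1}\setminus U_j .
\]
The sets $U_j$ and $W_j$ are $\ell$-domains. Let
\[
T_j=\one_{D\setminus U_j}H\one_{U_j},
\]
and let $\Pi_j$ be the projection onto the {\it entry sites} of $W_j$, that is, the sites of $W_j$ adjacent to $U_j$. We record three geometric facts.
\begin{itemize}
\item Each site belongs to at most one edge between $U_j$ and $D\setminus U_j$, so $\|T_j\|\leq1$.
\item We have $T_j=\Pi_jT_j$, and $T_j=T_j\one_{W_{j-1}}$ for $j\geq1$.
\item The entry sites of $W_j$ are at distance at least $w-1$ from the sites of $W_j$ adjacent to $W_{j+1}$.
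\end{itemize}
For $j\geq1$ define
\[
X_j=T_j\big(G_{U_j}-G_{W_{j-1}}\big)T_j^*,\qquad n_j=\#\{i:s_i(X_j)>\varepsilon\}.
\]
The Hermitian matrix $X_j=\Pi_jX_j\Pi_j$ is the part of the self-energy of $U_j$ that the last slab does not account for. It is measurable with respect to the $\sigma$-algebra $\mcF_j$ generated by the amplitudes of the edges meeting $U_j$.

Put $D_j=W_{j-1}\cup W_j$, and define the event
\[
\mcS_j=\{W_{j-1},\,W_j,\,D_j\text{ are regular, and }n_{j+1}=n_j\geq1\}\in\mcF_{j+1}.
\]
When $n_j\geq1$, choose in an $\mcF_j$-measurable way a unit eigenvector $v_j$ of $X_j$ whose eigenvalue $\xi_j$ satisfies $|\xi_j|>\varepsilon$. It is supported on the entry sites of $W_j$.

\begin{lem}\label{count}
If $W_{j-1},W_j,D_j$ are regular, then $n_{j+1}\leq n_j$. On $\mcS_j$ we have
\begin{equation}\label{pinned}
\big|\xi_j^{-1}-\langle v_j,G_{D_j}v_j\rangle\big|\leq\sqrt\varepsilon .
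\end{equation}
\end{lem}

\begin{proof}
Write $n=n_j$, $T=T_{j+1}$ and $\Pi=\Pi_j$. We work in $\ell^2(W_j)$. By \eqref{schur1},
\begin{equation}\label{gdef}
g:=\one_{W_j}G_{D_j}\one_{W_j}=(K_{W_j}-\Sigma^0)^{-1},\qquad\Sigma^0:=T_jG_{W_{j-1}}T_j^*,
\end{equation}
and $\one_{W_j}G_{U_{j+1}}\one_{W_j}=(g^{-1}-X_j)^{-1}$. Therefore
\[
X_{j+1}=T\big[(g^{-1}-X_j)^{-1}-G_{W_j}\big]T^* .
\]
Lemma \ref{coupling} gives $\|g\|,\|\Sigma^0\|\leq\beta$ and $\|Tg\Pi\|,\|TG_{W_j}\Pi\|\leq\varepsilon$.

Split $X_j=V\Xi V^*+X'$. Here $\Xi$ is the diagonal $n\times n$ matrix of the eigenvalues of modulus greater than $\varepsilon$. The columns of $V=\Pi V$ are corresponding orthonormal eigenvectors, and they include $v_j$ when $n\geq1$. The remainder satisfies $X'=\Pi X'\Pi$ and $\|X'\|\leq\varepsilon$.

Let $\tilde g=(g^{-1}-X')^{-1}$. Since $\varepsilon\beta\leq1/2$ and $\tilde g=g+gX'\tilde g$, we have
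\[
\|\tilde g\|\leq2\beta,\qquad\|\tilde g-g\|\leq2\varepsilon\beta^2,\qquad\|T\tilde g\Pi\|\leq2\varepsilon,\qquad\|T(\tilde g-g)T^*\|\leq2\varepsilon^3 .
\]
Also $g-G_{W_j}=G_{W_j}\Pi\Sigma^0\Pi g$, so $\|T(g-G_{W_j})T^*\|\leq\varepsilon^2\beta$. Consequently
\[
Y:=T(\tilde g-G_{W_j})T^*\quad\text{satisfies}\quad\|Y\|\leq\varepsilon/2 .
\]
By \eqref{wood},
\[
X_{j+1}=Y+(T\tilde gV)\,M^{-1}(T\tilde gV)^*,\qquad M=\Xi^{-1}-V^*\tilde gV .
\]
The last term has rank at most $n$, and it is absent if $n=0$. Hence $n_{j+1}\leq n$.

If $n_{j+1}=n\geq1$, then
\[
\varepsilon<s_n(X_{j+1})\leq\frac\varepsilon2+4\varepsilon^2s_n(M^{-1})=\frac\varepsilon2+\frac{4\varepsilon^2}{\|M\|}.
\]
Thus $\|M\|\leq8\varepsilon$. Taking the diagonal entry of $M$ that corresponds to $v_j$, we bound the left side of \eqref{pinned} by $8\varepsilon+2\varepsilon\beta^2\leq\sqrt\varepsilon$.
\end{proof}

We now show that a single free plaquette can destroy \eqref{pinned}.

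\begin{lem}\label{escape}
For every $j\geq1$, almost surely $\P(\mcS_j\mid\mcF_j)\leq1-\ell^{-d-1}$.
\end{lem}

\begin{proof}
Condition on $\mcF_j$. We may assume $n_j\geq1$. Then $v=v_j$ and $\theta=\xi_j^{-1}$ are fixed, while the amplitudes inside $W_j$ are still i.i.d.\ with law $\mu$. Fix an entry site $x^0$ with $|v(x^0)|\geq(3L)^{-d/2}$. Put
\[
\psi=G_{D_j}v,\qquad F=\langle v,G_{D_j}v\rangle .
\]

{\it Step 1: a site near $x^0$ where $\psi$ is not too small.}
Suppose that $\mcS_j$ holds. By \eqref{gdef}, $(K_{W_j}-\Sigma^0)\one_{W_j}\psi=v$. We evaluate this identity at $x^0$. The matrix $\Sigma^0$ is supported on the entry sites, and its entries are at most $\beta$ in modulus. For $|y-x^0|>\ell$, Lemma \ref{coupling}(1) gives $|\Sigma^0(x^0,y)|\leq e^{-\ell^{3/4}/2}$. Since $\|\psi\|\leq\beta$, these distant terms contribute less than $|v(x^0)|/2$. Hence there is $y^0\in W_j$ with
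\[
|y^0-x^0|\leq\ell,\qquad\dist(y^0_1,Z_j)\leq2,\qquad|\psi(y^0)|\geq\frac{(3L)^{-d/2}}{2(4d+(3\ell)^d\beta)}\geq e^{-\ell}.
\]

{\it Step 2: a plaquette whose deletion has a definite influence.}
The coordinate $y^0_1$ is one of the two outermost points at one end of an interval $\ell m+\{0,\dots,\ell-1\}\subset Z_{j+1}\setminus Z_j$. Let $e=\pm e_1$ point from this end into the interval. Starting at $y^0$, apply Lemma \ref{cone} repeatedly, moving each time to a maximizing site $x'$. Stop when the first coordinate has advanced by at least $\ell/8$.

At each step, $x+e$ lies in the same $\ell$-block as $x$, and its first coordinate is not an endpoint of the interval. So $x+e\in W_j$ and $v(x+e)=0$. We obtain a chain in $W_j$ of diameter at least $\ell/10$. It stays within distance $2\ell$ of $x^0$, and $|\psi|\geq(eC_*)^{-\ell}$ along it, where $e$ now denotes Euler's number. By Lemma \ref{coupling}(3), the chain contains a site $y$ with
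\begin{equation}\label{quiet}
\frac1{8d}\leq G_{D_j}|_{p(y)}\leq\beta .
\end{equation}

For any plaquette $p\subset W_j$, define
\[
\Sigma_p=\one_pHG_{D_j\setminus p}H\one_p,\qquad\varphi_p=\one_p(v+HG_{D_j\setminus p}v),\qquad F_p=\langle v,G_{D_j\setminus p}v\rangle .
\]
None of these depends on the four amplitudes of $p$. By \eqref{schur1} and \eqref{schur2}, we have $G_{D_j}|_p=(K_p-\Sigma_p)^{-1}$ and
\begin{equation}\label{delete}
F-F_p=\langle\varphi_p,(K_p-\Sigma_p)^{-1}\varphi_p\rangle=\big\langle\one_p\psi,(G_{D_j}|_p)^{-1}\one_p\psi\big\rangle .
\end{equation}
For $p=p(y)$, the bounds \eqref{quiet} give
\[
\|\Sigma_p\|\leq\|K_p\|+8d\leq12d,\qquad F-F_p\geq|\psi(y)|^2/\beta\geq2e^{-C_1\ell}.
\]
Moreover $|\theta-F|\leq\sqrt\varepsilon\leq e^{-C_1\ell}$ by \eqref{pinned}. We have shown that
\begin{equation}\label{cover}
\mcS_j\subset\bigcup_p\Omega_p,\qquad\Omega_p=\big\{\|\Sigma_p\|\leq12d,\ |\theta-F_p|\geq e^{-C_1\ell}\big\}.
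\end{equation}
The union runs over the plaquettes $p\subset W_j$ within distance $2\ell$ of $x^0$. This family is $\mcF_j$-measurable and has at most $(5\ell)^d$ members.

{\it Step 3: resampling the plaquette.}
Fix $p$ in this family, and condition also on all amplitudes except the four of $p$. This determines $\Sigma_p$, $\varphi_p$, $F_p$ and whether $\Omega_p$ occurs. On $\Omega_p$, apply Lemma \ref{plaq} with $s=\theta-F_p$. The matrix $K_p-\Sigma_p$ is almost surely invertible. So by \eqref{delete}, with conditional probability at least $c_0$,
\[
|\theta-F|\geq c_0e^{-C_1\ell}>\sqrt\varepsilon .
\]
In that case $\mcS_j$ fails, by Lemma \ref{count}. Therefore $\P(\mcS_j^c\mid\mcF_j)\geq c_0\P(\Omega_p\mid\mcF_j)$ for each $p$. Summing over $p$ and using \eqref{cover}, we obtain
\[
\P(\mcS_j\mid\mcF_j)\leq c_0^{-1}(5\ell)^d\,\P(\mcS_j^c\mid\mcF_j),
\]
which implies the lemma.
\end{proof}

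\subsection{The Wegner estimate}

\begin{thm}\label{wegner}
Let $D$ be an $S$-domain contained in a cube of side $3L$. Then
\[
\P\big(D\text{ contains at most $\ell^2$ bad $\ell$-blocks, and }\|G_D\|>e^S\big)\leq e^{-\ell^3}.
\]
\end{thm}

\begin{proof}
Fix $\mcB$ as in \S\ref{slabs}. Let $\mcG$ be the event that all $\ell$-blocks of $D$ outside $\mcB$ are good. On $\mcG$, every $\ell$-domain in $D$ that avoids $\mcB$ is regular. There are at most $e^{C\ell^2\log\ell}$ choices of $\mcB$, so it suffices to prove
\begin{equation}\label{goal}
\P(\mcG\cap\{\|G_D\|>e^S\})\leq e^{-\ell^{d+3}}.
\end{equation}

{\it Step 1: on $\mcG$ we have $n_1\leq\ell^{d+2}$.}
Let $U'$ be $U_1$ with the blocks of $\mcB$ removed. By Appendix \ref{app}, $G_{U_1}-G_{U'}$ has rank at most $\ell^{d+2}$. By \eqref{res},
\[
T_1(G_{U'}-G_{W_0})T_1^*=(T_1G_{W_0}\Pi_0)\,T_0\,(\one_{U_0}G_{U'}T_1^*).
\]
Both $W_0$ and $U'$ are regular, so this has norm at most $\varepsilon^2$ by Lemma \ref{coupling}(2). The claim follows.

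{\it Step 2: with high probability $n_J=0$.}
Let $N$ be the number of $j\in\{1,\dots,J-1\}$ for which $\mcS_j$ fails. On $\mcG$ the sequence $n_j$ is nonincreasing, by Lemma \ref{count}. If also $n_J\geq1$, then each failure of $\mcS_j$ is a strict decrease, and so $N\leq\ell^{d+2}$. By Lemma \ref{escape} and successive conditioning,
\[
\E\,2^{-N}\leq\big(1-\tfrac12\ell^{-d-1}\big)^{J-1}.
\]
Since $J=\ell^{2d+5}$, Markov's inequality gives
\[
\P(\mcG\cap\{n_J\geq1\})\leq2^{\ell^{d+2}}\exp\big(-\tfrac12(J-1)\ell^{-d-1}\big)\leq e^{-\ell^{d+3}}.
\]

{\it Step 3: on $\mcG\cap\{n_J=0\}$ we have $\|G_D\|\leq e^S$.}
Put $A=D\setminus U_J$ and $g=\one_AG_{A\cup W_{J-1}}\one_A$. Then $\|g\|\leq\beta$ and $\|X_J\|\leq\varepsilon$. So \eqref{schur1} gives
\begin{equation}\label{outside}
\|\one_AG_D\one_A\|=\|(g^{-1}-X_J)^{-1}\|\leq2\beta .
\end{equation}

We use the cone property to control the sites of $U_J$. Note that
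\[
|Z_J|\leq\ell^2(\ell+2Jw)\leq3\ell^{2d+9}=3S/\ell .
\]
Let $K_D\psi=f$, and let $m(s)$ be the maximum of $|\psi|$ on $\{x_1=s\}$. Given $x\in U_J$, let $I$ be the interval $Sn+\{0,\dots,S-1\}$ that contains $x_1$. By symmetry, assume that $x_1$ is in the left half of $I$. Since $D$ is an $S$-domain, $z\in D$ implies $z+e_1\in D$ whenever $z_1,z_1+1\in I$. So Lemma \ref{cone} gives
\[
m(s)\leq C_*\big(\max\{m(s+1),m(s+2)\}+\|f\|\big)\qquad\text{for }s,s+1\in I .
\]
Within $|Z_J|+2$ steps to the right of $x_1$ we meet two consecutive points outside $Z_J$, and they still lie in $I$. Hence $|\psi(x)|\leq e^{CS/\ell}(\|\one_A\psi\|+\|f\|)$. It follows that
\[
\|G_Df\|\leq e^{S/4}\big(\|\one_AG_Df\|+\|f\|\big)\qquad\text{for all }f\in\ell^2(D).
\]
Taking $f$ supported in $A$ and using \eqref{outside}, we get
\[
\|\one_AG_D\|=\|G_D\one_A\|\leq e^{S/4}(2\beta+1).
\]
Taking arbitrary $f$ then gives $\|G_D\|\leq e^S$. This proves \eqref{goal}.
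\end{proof}

\subsection{Proof of Theorem \ref{Green}}
The case $k=0$ is Theorem \ref{initial}. Assume \eqref{badprob} at scale $\ell=\ell_k$, and let $B$ be an $L$-block.

Two $\ell$-blocks whose indices are distinct and congruent modulo $3$ are bad independently. So the probability that $B^*$ contains more than $\ell^2$ bad $\ell$-blocks is at most
\[
3^d\big((3L)^de^{-\ell^\kappa}\big)^{\ell^2/3^d}\leq e^{-\ell^2}.
\]
Apply Theorem \ref{wegner} to all sets
\[
\Lambda\cap\{x_i\geq s\},\qquad\Lambda\subset B^*\text{ an $L$-cell},\quad1\leq i\leq d,\quad s\in S\Z .
\]
There are at most $CL$ such sets, and they include the cells themselves. Thus, outside an event of probability at most
\[
e^{-\ell^2}+CLe^{-\ell^3}\leq e^{-\ell}=e^{-L^\kappa},
\]
the cube $B^*$ contains at most $\ell^2$ bad $\ell$-blocks, and $\|G_D\|\leq e^S$ for each of these sets $D$. We show that every $L$-cell $\Lambda\subset B^*$ is then good.

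{\it Proof of \textbf{(G1)}.}
Since $G_\Lambda$ is Hermitian, we may assume that $x_i-y_i=|x-y|$ for some $i$. Put $\psi=G_\Lambda\delta_y$ and
\[
m(s)=\max_{z_i=s}|\psi(z)|,\qquad u(s)=\max_{z_i\geq s}|\psi(z)|\leq e^S .
\]
For $s\in S\Z$ with $s>y_i$, apply \eqref{res} to $\Lambda\cap\{z_i\geq s\}$. This gives
\begin{equation}\label{halfspace}
u(s)\leq e^{2S}m(s-1).
\end{equation}
Call $[s,s')$ {\it clean} if $s,s'\in S\Z$, $s>y_i$, and $\Lambda\cap\{s\leq z_i<s'\}$ contains no bad $\ell$-block. We claim that for a clean interval
\begin{equation}\label{clean}
u(s')\leq e^{2S^2}e^{-\gamma'(s'-s)}u(s-1).
\end{equation}
This is trivial if $s'-s\leq S^2$. Otherwise put $s''=s'-S^2$. Apply \eqref{res} and Lemma \ref{coupling}(1) to the regular domain $\Lambda\cap\{s\leq z_i<s'\}$ to get
\[
m(s''-1)\leq e^S\big(e^{-\gamma'(s''-s)}u(s-1)+e^{-\gamma'S^2}u(s'')\big).
\]
Insert this into \eqref{halfspace} at $s''$. Since $e^{3S-\gamma'S^2}\leq1/2$, we obtain
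\[
u(s')\leq u(s'')\leq2e^{3S}e^{-\gamma'(s''-s)}u(s-1),
\]
which proves \eqref{clean}.

The maximal clean intervals with $s'\leq x_i$ number at most $\ell^2+1$. They are separated from each other, and their total length is at least $|x-y|-(\ell^2+2)S$. Multiplying the bounds \eqref{clean}, we get
\[
|G_\Lambda(x,y)|\leq u(x_i)\leq e^{3\ell^2S^2}e^{-\gamma'|x-y|}\leq e^{\sqrt L}e^{-\gamma_{k+1}|x-y|},
\]
because $\ell^2S^2=\ell^{4d+22}$ and $\sqrt L=\ell^{5d+25}$.

{\it Proof of \textbf{(G2)}.}
Take a chain in $\Lambda$ of diameter at least $L/10$. Project it to a coordinate axis on which its extent is at least $L/10$. The $S^2$-neighborhoods of the bad $\ell$-blocks project to at most $\ell^2$ intervals, each of length at most $3S^2$. So the projected chain crosses an interval of length $\ell$ that meets none of them. This gives a subchain of diameter at least $\ell/10$, at distance at least $S^2$ from all bad $\ell$-blocks of $\Lambda$.

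Let $\Lambda'$ be $\Lambda$ with its bad $\ell$-blocks removed. It is regular, so Lemma \ref{coupling}(3) gives a site $y$ on the subchain with $G_{\Lambda'}|_{p(y)}\geq\alpha_k-e^{-\sqrt\ell}$. By \eqref{res} and Lemma \ref{coupling}(1),
\[
\big\|G_\Lambda|_{p(y)}-G_{\Lambda'}|_{p(y)}\big\|\leq CL^de^{\sqrt\ell}e^{-\gamma'S^2}e^S\leq e^{-\sqrt\ell}.
\]
Hence $G_\Lambda|_{p(y)}\geq\alpha_{k+1}$. This completes the induction. \qed

\section{Proof of Theorem \ref{Main}: from a fixed energy to all energies}\label{sec4}

Put $\gamma=\gamma_0/2$. For an $\ell_k$-block $B$, let $\mcE(B)$ be the set of $E\in\mcI$ such that either $E\in\sigma(H_{B^*})$ or
\[
|G_{B^*}(x,y)|\geq2e^{\sqrt{\ell_k}}e^{-\gamma|x-y|}\qquad\text{for some }x,y\in B^* .
\]
By Theorem \ref{Green}, $\P(E\in\mcE(B))\leq e^{-\ell_k^\kappa}$ for every fixed $E\in\mcI$. The next statement makes this uniform in $E$. For related reductions, see \cite{ETV11,Chu14}.

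\begin{thm}\label{twobox}
If $B_1,B_2$ are $\ell_k$-blocks with $B_1^*\cap B_2^*=\emptyset$, then
\[
\P\big(\mcE(B_1)\cap\mcE(B_2)\neq\emptyset\big)\leq C\ell_k^{3d}e^{-\ell_k^\kappa}.
\]
\end{thm}

\begin{proof}
The set $\mcE(B)$ is closed. For fixed $x,y$, the function $E\mapsto|G_{B^*}(x,y)|^2$ is rational of degree at most $2|B^*|$, and it tends to zero at infinity. Hence $\mcE(B)$ is a union of at most $C\ell_k^{3d}$ closed intervals, some of which may be points.

If two closed intervals meet, then one of them contains the left endpoint of the other. The left endpoints for $B_1$ are independent of $\mcE(B_2)$. Conditionally on the amplitudes in $B_1^*$, each of them therefore lies in $\mcE(B_2)$ with probability at most $e^{-\ell_k^\kappa}$. The same holds with the two blocks exchanged, and a union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The remaining argument follows \cite{DK89}. Let $B_k(x)$ be the $\ell_k$-block containing $x$. Suppose that $H\psi=E\psi$ pointwise and $E\in\mcI\setminus\mcE(B_k(x))$. Expressing $\psi(x)$ through the values of $\psi$ just outside $B_k(x)^*$, we get
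\begin{equation}\label{poisson}
|\psi(x)|\leq\max_{\ell_k<|z-x|\leq2\ell_k}e^{-\gamma|x-z|/2}|\psi(z)| .
\end{equation}
Note also that $B_k(x)^*$ and $B_k(y)^*$ are disjoint when $|x-y|\geq3\ell_k$.

By Theorem \ref{twobox} and the Borel--Cantelli lemma, almost surely the following holds for all large $k$:
\[
\mcE(B_k(x))\cap\mcE(B_k(y))=\emptyset\qquad\text{whenever }|x|,|y|\leq\ell_{k+1}^2\text{ and }|x-y|\geq3\ell_k .
\]
Let $\psi$ be a polynomially bounded solution with $E\in\mcI$ and $\psi(x^0)\neq0$. By \eqref{poisson}, $E\in\mcE(B_k(x^0))$ for all large $k$. So for large $k$, \eqref{poisson} applies at every site whose distance from $x^0$ lies between $4\ell_k$ and $12\ell_{k+1}$.

Given $x$ far from $x^0$, choose $k$ with $8\ell_k\leq|x-x^0|<8\ell_{k+1}$. Iterate \eqref{poisson} from $x$ until the total length of the steps first exceeds $|x-x^0|/2$. The final site is within distance $|x-x^0|$ of $x$. Hence
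\[
|\psi(x)|\leq e^{-\gamma|x-x^0|/4}\max_{|z-x|\leq|x-x^0|}|\psi(z)|,
\]
and $\psi$ decays exponentially. By Shnol's theorem (see \cite{Kir08}), spectrally almost every energy admits a nonzero polynomially bounded solution. Thus spectrally almost every $E\in\mcI$ is an eigenvalue. The eigenvalues form a countable set, so the spectrum in $\mcI$ is pure point.

It remains to prove \eqref{SDL}. By the Cauchy--Schwarz inequality, $\sum_E|P_E(z,z')|\leq1$ for all $z,z'$. So we may assume that $3\ell_k\leq|x-y|<3\ell_{k+1}$ for some $k\geq 0$. Suppose that $\mcE(B_k(x))$ and $\mcE(B_k(y))$ are disjoint. For each eigenvalue $E\in\mcI$ we can then apply \eqref{poisson} either to $P_E\delta_y$ at $x$ or to $P_E\delta_x$ at $y$. Summing over $E$ gives
\[
\sum_{E\in\mcI}|P_E(x,y)|\leq2(5\ell_k)^de^{-\gamma\ell_k/2}.
\]
By Theorem \ref{twobox}, the expectation of the left side is therefore at most $C\ell_k^{3d}e^{-\ell_k^\kappa}$. Since $\ell_k>(|x-y|/3)^\kappa$, this proves \eqref{SDL} with $\zeta=\kappa^2/2$. The lower edge follows from the symmetry $H\mapsto-H$.
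\end{proof}

\appendix
\section{Resolvent and Schur complement identities}\label{app}

Let $\Lambda$ be the disjoint union of $\Lambda_1$ and $\Lambda_2$, and assume that $K_\Lambda$ and $K_{\Lambda_2}$ are invertible. Restricting the equation $K_\Lambda\psi=v$ to $\Lambda_2$ gives the resolvent identity
\begin{equation}\label{res}
\one_{\Lambda_2}G_\Lambda=G_{\Lambda_2}+G_{\Lambda_2}H\one_{\Lambda_1}G_\Lambda .
\end{equation}
Put $\Sigma=\one_{\Lambda_1}HG_{\Lambda_2}H\one_{\Lambda_1}$ and $\varphi=\one_{\Lambda_1}(v+HG_{\Lambda_2}v)$. Substituting \eqref{res} into the equation on $\Lambda_1$ shows that $K_{\Lambda_1}-\Sigma$ is invertible, and that
\begin{gather}
\one_{\Lambda_1}G_\Lambda\one_{\Lambda_1}=(K_{\Lambda_1}-\Sigma)^{-1},\label{schur1}\\
\one_{\Lambda_1}G_\Lambda v=(K_{\Lambda_1}-\Sigma)^{-1}\varphi,\qquad\langle v,G_\Lambda v\rangle=\langle v,G_{\Lambda_2}v\rangle+\langle\varphi,(K_{\Lambda_1}-\Sigma)^{-1}\varphi\rangle .\label{schur2}
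\end{gather}
In particular, $G_\Lambda-G_{\Lambda_2}$ has rank at most $|\Lambda_1|$.

Finally, suppose that the matrices $g$, $\Xi$ and $g^{-1}-V\Xi V^*$ are invertible. Then so is $\Xi^{-1}-V^*gV$, and the Woodbury identity reads
\begin{equation}\label{wood}
(g^{-1}-V\Xi V^*)^{-1}=g+gV(\Xi^{-1}-V^*gV)^{-1}V^*g .
\end{equation}

\end{document}
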